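\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rgrad}{\mathsf{rgrad}}
\newcommand{\ACIT}{\mathsf{ACIT}}
\newcommand{\EquSLP}{\mathsf{EquSLP}}
\newcommand{\PosSLP}{\mathsf{PosSLP}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\poly}{poly}

\begin{document}
\title[Circuits and geodesic convexity]{Arithmetic circuits as geodesically convex minimization and hardness of the null cone problem}
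\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that minimizing an explicit geodesically convex function on positive-definite matrices, with the affine-invariant metric, is enough to evaluate arbitrary arithmetic circuits. The function is the cost of tensor scaling, whose Riemannian gradient and Hessian are bounded and have closed forms. From a division-free program with $s$ gates we construct a symmetric $n\times n\times n$ tensor, with $n=O(s)$ and entries $0,\pm1$, whose optimal value is an affine function of the logarithm of the absolute value of the output. It follows that polynomial identity testing reduces to the null cone problem for cubic forms and for three-tensors. Placing either problem in $\mathsf{P}$, or even in $\mathsf{NP}$, would therefore prove circuit lower bounds. It also follows that computing $n$ binary digits of the optimal value is hard for $\PosSLP$, the problem that captures polynomial time with exact real arithmetic. The main step is a universality theorem: the null cone problem for any system of tensors under a product of general linear groups reduces to that for a single cubic form.
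\end{abstract}
\maketitle

\section{Introduction}
This article concerns the following question. A matrix manifold carries a metric whose geodesics, gradient and Hessian have closed forms, and an explicit cost function is convex along these geodesics. Can the optimal value be computed in time polynomial in the size of the data and in the number of correct digits? We study this question for positive-definite matrices with the affine-invariant metric, and for the cost function of \emph{tensor scaling}. Given a nonzero tensor $T\in\C^n\otimes\C^n\otimes\C^n$, it is the function of three Hermitian positive-definite matrices
\begin{equation}\label{eq:cost}
\varphi_T(P_1,P_2,P_3)=\log\langle T,(P_1\otimes P_2\otimes P_3)T\rangle-\frac1n\sum_{i=1}^3\log\det P_i .
\end{equation}
We write $\val(T)=\inf\varphi_T$. The tensor is \emph{semistable} if $\val(T)$ is finite, and lies in the \emph{null cone} otherwise.

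We prove that $\val(T)$ can encode the output of any arithmetic circuit of size proportional to $n$. As applications, deciding whether $\varphi_T$ is bounded below is at least as hard as \emph{polynomial identity testing}, and computing its infimum to high accuracy is at least as hard as \emph{deciding the sign of an integer given by a circuit}. Both statements persist when $T$ is real and symmetric and the variable is a single real positive-definite matrix.

\subsection{Background}
Optimization on a matrix manifold \cite{EAS,AMS} starts from a metric for which the derivatives of the cost can be evaluated. Nguyen \cite{Nguyen} gave a general procedure for this and applied it to several families of non-constant metrics, among them the affine-invariant metric. A reason to prefer this last metric is that many costs that are not convex in the entries of the matrix become convex along its geodesics \cite{SraHosseini}. Local methods then converge to the global infimum, and one may hope for the polynomial running times familiar from convex programming.

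The hope is realized in two important cases. If the matrices $P_i$ in \eqref{eq:cost} are diagonal, the problem is a geometric program and can be solved in polynomial time \cite{BLNW}. If one of the three matrices is frozen, it is operator scaling. In that case boundedness can be decided in deterministic polynomial time \cite{GGOW,IQS}, and the optimal value can be found to accuracy $\epsilon$ in time polynomial in $\log(1/\epsilon)$ \cite{AGLOW}. These results derandomized identity testing for noncommutative rational formulas.

For the function \eqref{eq:cost} itself, a point with gradient of norm at most $\epsilon$ can be found, when $T$ is semistable, in time polynomial in $1/\epsilon$ \cite{BGOWW}. Second-order and interior-point methods reach accuracy $\epsilon$ at a cost polynomial in $\log(1/\epsilon)$ and in the distance to an approximate minimizer \cite{BFGOWW,HNW}. That distance can be exponential in $n$ \cite{FranksReichenbach}. Two questions are central to the program of noncommutative optimization laid out in \cite{BFGOWW}. Is the null cone problem in $\mathsf P$, or at least in $\mathsf{NP}\cap\mathsf{coNP}$? Can the optimal value be computed in time polynomial in the input size and $\log(1/\epsilon)$? Our results give lower bounds, by reduction, for both.

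\subsection{Riemannian gradient and Hessian of the cost}\label{sec:grad}
The affine-invariant metric at $P$ is $\Tr(P^{-1}\xi P^{-1}\eta)$. Its geodesics through $P$ are the curves $P^{1/2}\exp(\tau A)P^{1/2}$ with $A$ Hermitian, and the speed of such a curve is the Frobenius norm $\|A\|$. We use the product metric on triples. For a nonzero tensor $S$, the \emph{first marginal} is the matrix
$$\rho_1(S)_{ab}=\|S\|^{-2}\sum_{c,d}S_{acd}\overline{S_{bcd}},$$
and $\rho_2,\rho_3$ are defined in the same way from the other two indices.

Put $S=(P_1^{1/2}\otimes P_2^{1/2}\otimes P_3^{1/2})T$ and $\cA=A_1\otimes I\otimes I+I\otimes A_2\otimes I+I\otimes I\otimes A_3$. Along the geodesic with direction $(A_1,A_2,A_3)$, the cost equals $\log\langle S,e^{\tau\cA}S\rangle-\frac\tau n\sum_i\Tr A_i$ up to a constant. Its first derivative at $\tau=0$ is $\sum_i\Tr A_i(\rho_i(S)-I/n)$, so
\begin{equation}\label{eq:grad}
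\begin{gathered}
(\rgrad\,\varphi_T)_i=P_i^{1/2}\bigl(\rho_i(S)-I/n\bigr)P_i^{1/2},\\
\|\rgrad\,\varphi_T\|^2=\sum_{i=1}^3\|\rho_i(S)-I/n\|^2\le 3 .
\end{gathered}
\end{equation}
Its second derivative is the variance of $\cA$ in the state $S/\|S\|$, which lies between $0$ and $3\sum_i\|A_i\|^2$. Thus $\varphi_T$ is geodesically convex, and its gradient and Hessian are bounded by absolute constants.

\subsection{Identity testing and sign testing}\label{sec:slp}
A \emph{straight-line program} with $s$ gates defines integers $z_1,\dots,z_s$ by
$$z_1=1,\qquad z_i=z_{i'}\circ_i z_{i''}\quad(2\le i\le s),$$
where $i',i''<i$ and $\circ_i\in\{+,-,\times\}$. The indices $i',i''$ form its \emph{wiring}, and $z=z_s$ is its output. By induction $|z_i|\le2^{2^{i-1}}$. The output may have exponentially many digits.

The problem $\EquSLP$ asks whether $z=0$, and $\PosSLP$ asks whether $z>0$. The problem $\ACIT$, or polynomial identity testing, asks whether a division-free arithmetic circuit over $\Z$ computes the zero polynomial. We quote the following results.
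\begin{itemize}
\item[1.] $\ACIT$ and $\EquSLP$ are equivalent under polynomial-time many-one reductions \cite{ABKM}.
\item[2.] If $\ACIT\in\mathsf{NP}$, then $\mathsf{NEXP}\not\subset\mathsf{P/poly}$ or the permanent has no arithmetic circuits of polynomial size \cite{KI}.
\item[3.] $\mathsf P^{\PosSLP}$ is the class of languages decided in polynomial time by constant-free machines with exact real arithmetic and comparisons. It contains the sum-of-square-roots problem \cite{ABKM}.
\end{itemize}
While $\ACIT$ has an efficient randomized algorithm, none is known for $\PosSLP$. Assuming a conjecture on circuits for radicals of polynomials, $\PosSLP\in\mathsf{BPP}$ would imply $\mathsf{NP}\subset\mathsf{BPP}$ \cite{BJ}.

\subsection{Notations}
A \emph{tensor of size $n$} is an element of $\C^n\otimes\C^n\otimes\C^n$. We identify a cubic form in $n$ variables with the symmetric tensor of its third partial derivatives. A matrix $g\in\GL_n$ acts on it by $g\otimes g\otimes g$. An \emph{invariant} of tensors of size $n$ is a polynomial invariant under $\SL_n\times\SL_n\times\SL_n$. Logarithms are natural and $\log0=-\infty$. The main symbols introduced later are listed below.
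\begin{center}
\begin{tabular}{cl}
\hline
Symbol & Meaning\\
\hline
$E_x$, $d_x$ & a vector space of a tensor system, and its dimension\\
$t=(t_e)\in V$ & a tensor system, with one tensor $t_e$ for each slot $e$\\
$\theta$, $q$ & a rational weight, and a common denominator of its entries\\
$T(t)$ & the symmetric tensor attached to $t$ in Theorem \ref{thm:universal}\\
$L$, $[W]$ & a block-diagonal group, and the determinant on the block $W$\\
$Z(t)$, $w$ & the invariant that runs a program, and its degree\\
\hline
\end{tabular}
\end{center}

\subsection{Our contribution}
The central formula is proved in Theorem \ref{thm:value}. From a straight-line program with $s$ gates and output $z$ we construct, in polynomial time, an integer $w\le2^s$ and two symmetric tensors $T,T^0$ of size $n=O(s)$ with entries $0,\pm1$. The tensor $T^0$ is semistable, and
$$\val(T)=\val(T^0)+\frac{6}{nw}\log|z| .$$
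The construction and its consequences are as follows.
\begin{itemize}
\item[1.] \emph{Cubic forms are universal} (Theorem \ref{thm:universal}). The null cone problem for any tuple of mixed tensors under a product of general linear groups reduces in polynomial time to the null cone problem for one cubic form. So does the problem for a tensor of any order under a product of special linear groups.
\item[2.] \emph{Identity testing reduces to the null cone problem} (Theorem \ref{thm:hard}), both for cubic forms and for three-tensors. A deterministic polynomial-time algorithm for either would derandomize $\ACIT$. Even a proof of membership in $\mathsf{NP}$ would give circuit lower bounds.
\item[3.] \emph{Approximating the optimal value is hard} (Theorem \ref{thm:hard}). For semistable tensors, it is $\ACIT$-hard at accuracy $1/(12n)$ and $\PosSLP$-hard at accuracy $2^{-n}$. Hence no algorithm computes $\val(T)$ to accuracy $\epsilon$ in time $\poly(n,\log(1/\epsilon))$ unless $\PosSLP\in\mathsf P$, and no randomized algorithm does so unless $\PosSLP\in\mathsf{BPP}$.
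\end{itemize}
These statements apply to all algorithms, whether or not they follow geodesics or write down a minimizer. They are reductions, and we do not prove $\mathsf{NP}$-hardness. In particular, item 2 is compatible with the null cone problem being in $\mathsf P$. It identifies what a proof of that would have to accomplish.

\subsection{Related works and outline}
The known obstructions to fast geodesically convex optimization concern oracle models or particular families of methods. Negative curvature forces the number of first-order queries to grow with the radius of the domain \cite{CB}, which is why the question in \cite{CMB} allows a polynomial dependence on that radius. It also obstructs good barriers for interior-point methods \cite{CNW}. Franks and Reichenbach \cite{FranksReichenbach} proved exponential bounds on the margin and the diameter in tensor scaling. For recent algorithms on moment polytopes, see \cite{DSW}. The $\mathsf{NP}$-hardness results for matrix manifolds in \cite{LLY} concern costs that need not be geodesically convex. Exact feasibility of semidefinite programs is $\PosSLP$-hard \cite{TV}.

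In invariant theory, Makam and Wigderson \cite{MW} showed that the variety underlying symbolic determinant identity testing is not itself a null cone. Our result shows that identity testing nevertheless reduces to a null cone. Orbit closure containment is $\mathsf{NP}$-hard \cite{BILPS}. The closest work to ours is that of Lysikov and Walter \cite{LW}, who use contraction invariants to construct reductions between orbit closure intersection problems and prove hardness for graph isomorphism. The null cone problem is the special case in which one of the two orbits is zero, and we know of no earlier result giving it the hardness proved here. Theorem \ref{thm:universal} parallels the universality of three-tensors for isomorphism \cite{FGS,GQ}. Membership in the moment polytope of a \emph{generic} tensor is in $\mathsf{NP}\cap\mathsf{coNP}$ \cite{BCMW}, whereas our problems concern a given tensor.

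Three ingredients are borrowed. Free supports go back to Franz \cite{Franz} and were used for lower bounds in \cite{DM,FranksReichenbach}. Evaluating a circuit by bilinear maps is the idea behind the $\ACIT$-hardness of equivalence for multiplicity tree automata \cite{MarusicWorrell}. The iteration in Lemma \ref{lem:sign} is a scaled Newton iteration for the sign function, as in \cite{BX}.

Section \ref{sec:invariants} relates $\val$ to invariants, and Section \ref{sec:example} treats a commutative example. Sections \ref{sec:systems} and \ref{sec:cubic} prove the universality theorem. Sections \ref{sec:programs} and \ref{sec:hard} apply it to straight-line programs.

\section{Invariants and optimization on positive-definite matrices}\label{sec:invariants}
We use three classical facts about a linear action of a complex reductive group, with a Hermitian norm preserved by a maximal compact subgroup. Every orbit closure contains exactly one closed orbit, and two vectors lead to the same closed orbit if and only if all invariant polynomials agree on them \cite{MFK}. A vector of minimal norm in its orbit has a closed orbit \cite{KN}. If $0$ lies in an orbit closure, it is a limit along a one-parameter subgroup; this is the Hilbert--Mumford criterion \cite{MFK}. The next proposition collects standard consequences; compare \cite{BGOWW,BFGOWW}.

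\begin{proposition}\label{prop:basic}
Let $T,T'$ be nonzero tensors of size $n$, and put $\gamma_n=1/(\sqrt{3n}\,(3n)!)$.
\begin{itemize}
\item[1.] $\val(T)=-\infty$ if and only if every homogeneous invariant of positive degree vanishes at $T$.
\item[2.] If $\lambda\ne0$ and $J(T)=J(\lambda T')$ for every invariant $J$, then $\val(T)=\val(T')+2\log|\lambda|$.
\item[3.] If $T$ is semistable, then $\inf\|\rgrad\,\varphi_T\|=0$. Otherwise $\|\rgrad\,\varphi_T\|\ge\gamma_n$ everywhere.
\item[4.] If $T$ is symmetric, then $\val(T)=\inf_P\varphi_T(P,P,P)$. If it is also real, $P$ may be taken real.
\end{itemize}
\end{proposition}
\begin{proof}
The cost does not change when $P_i$ is multiplied by a positive scalar. Writing $P_i=g_i^*g_i$ with $g_i\in\SL_n$, we see that $e^{\val(T)}$ is the minimum of the squared norm on the closure of the orbit of $T$ under $\SL_n^3$. A minimizer $T_0$ has a closed orbit. So $e^{\val(T)}$ is the minimum of the squared norm on the unique closed orbit in that closure, and this orbit is determined by the values of the invariants. This proves items 1 and 2.

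If $T_0\neq0$, its marginals equal $I/n$ by minimality. Approaching $T_0$ within the orbit of $T$, we get $\inf\|\rgrad\,\varphi_T\|=0$ from \eqref{eq:grad}. Suppose instead that $T$ is in the null cone. Then so is the tensor $S$ of Section \ref{sec:grad}, at any point $(P_1,P_2,P_3)$. By the Hilbert--Mumford criterion, there are bases of the three factors and real vectors $a,b,c$, each with sum zero, such that $a_i+b_j+c_k\ge1$ whenever $S_{ijk}\ne0$. Applying Gram--Schmidt in order of decreasing weight, we may take the bases orthonormal. These conditions on $(a,b,c)$ form a linear system in $3n$ unknowns with coefficients $0,\pm1$. By Cramer's rule it has a solution with entries at most $(3n)!$ in absolute value. Take for $A_1,A_2,A_3$ the corresponding diagonal operators. The derivative of the cost in this direction is $\|S\|^{-2}\sum|S_{ijk}|^2(a_i+b_j+c_k)\ge1$, and the direction has norm at most $1/\gamma_n$. This proves item 3.

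For item 4, a nonempty sublevel set of $\varphi_T$ is a closed convex subset of a Hadamard manifold. It is preserved by permutations of the three matrices, and by complex conjugation if $T$ is real. A finite group of isometries preserving such a set fixes a point in it \cite[Chapter II.2]{BH}.
\end{proof}

By item 4, a cubic form is a null form for $\SL_n$, in the sense of Hilbert, exactly when $\val(T)=-\infty$. We now give a criterion that tests semistability on block-diagonal matrices only.

\begin{definition}
Partition the standard basis of $\C^n$ into \emph{blocks}. A \emph{type} is a multiset of three blocks. A set $\cS$ of types is \emph{free} if no multiset of two blocks is contained in two different members of $\cS$. Let $\cU_\cS$ be the space of symmetric tensors $U$ such that $U_{abc}=0$ unless the blocks of $a,b,c$ form a type in $\cS$.
\end{definition}

The group $L$ of invertible block-diagonal matrices preserves $\cU_\cS$. We identify a block with the subspace $W$ that it spans, and write $[W]$ for the character $g\mapsto\det(g|_W)$ of $L$. Characters are written additively, so that $\det=\sum_W[W]$. A polynomial $h$ on $\cU_\cS$ has \emph{weight} $\chi$ if $h(g\cdot U)=\chi(g)h(U)$ for all $g\in L$.

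\begin{proposition}\label{prop:free}
Let $\cS$ be free and $T\in\cU_\cS$. If some polynomial $h$ on $\cU_\cS$ of weight $K\sum_W[W]$, with $K\ge1$, satisfies $h(T)\ne0$, then $T$ is semistable.
\end{proposition}
\begin{proof}
The action of scalar matrices shows that $h$ is homogeneous of positive degree. Since $h$ is constant on the closure of $(L\cap\SL_n)\cdot T$, this closure does not contain $0$. Let $T_0\in\cU_\cS$ be a point of minimal norm in it. As $T_0$ is symmetric, its three marginals are one matrix $\rho$. Minimality gives $\Tr(A\rho)=0$ for every block-diagonal Hermitian $A$ of trace zero.

Suppose that $a$ and $b$ lie in different blocks. If $(T_0)_{acd}$ and $(T_0)_{bcd}$ were both nonzero, the blocks of $c,d$ would be contained in two different types of $\cS$. Hence $\rho_{ab}=0$. So $\rho$ is block-diagonal, and therefore $\rho=I/n$.

By \eqref{eq:grad}, the triple $(I,I,I)$ is a critical point of the geodesically convex function $\varphi_{T_0}$. Thus $T_0$ is semistable. Every invariant takes the same value at $T$ and $T_0$, so $T$ is semistable by Proposition \ref{prop:basic}.
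\end{proof}

\section{An example}\label{sec:example}
Take blocks of size one and the cubic form
$$\frac{c_1}{6}y_1^3+\sum_{i=2}^n\frac{c_i}{2}\,y_{i-1}y_i^2,\qquad c_i\ne0 .$$
Its set of types is free. The coordinate $c_1$ has weight $3[y_1]$, and $c_i$ has weight $[y_{i-1}]+2[y_i]$ for $i\ge2$. The formal product $\prod c_i^{m_i}$ has weight $\sum[y_i]$ for the positive exponents
$$m_i=\tfrac13\bigl(1-(-\tfrac12)^{n+1-i}\bigr)\quad(i\ge2),\qquad m_1=\tfrac13(1-m_2).$$
A power of this product is a polynomial, so the form is semistable by Proposition \ref{prop:free}. Diagonal matrices act transitively on these forms, and $\val(g\cdot T)=\val(T)+\frac6n\log|\det g|$. Hence
$$\val(T)=\text{constant}+\frac6n\sum_im_i\log|c_i| .$$
The denominators of the $m_i$ grow like $2^n$, so the optimal value is the logarithm of a monomial of exponential degree, suitably rescaled. A monomial admits no cancellation. To obtain sums as well as products, we will use blocks of dimension greater than one.

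\section{Tensor systems: weights and normal form}\label{sec:systems}
\begin{definition}
A \emph{format} consists of spaces $E_x=\C^{d_x}$, indexed by a finite set $X$, and of finitely many \emph{slots}. Each slot $e$ has a nonempty list of \emph{legs}. A leg is either a \emph{plus leg} on some $x$, standing for $E_x$, or a \emph{minus leg} on some $x$, standing for $E_x^*$. Every space carries at least one leg. Let $V_e$ be the tensor product of the legs of $e$. A \emph{tensor system} is an element $t=(t_e)$ of $V=\bigoplus_eV_e$.
\end{definition}

The group $G=\prod_x\GL(E_x)$ acts on $V$. A polynomial $f$ on $V$ has \emph{weight} $\omega\in\Z^X$ if $f(g\cdot t)=\prod_x\det(g_x)^{\omega_x}f(t)$. For $\theta\in\Q^X$, we call $t$ \emph{$\theta$-semistable} if $f(t)\ne0$ for some $f$ that is homogeneous of a degree $N\ge1$ and has weight $N\theta$. This is a projective version of King's notion \cite{King}, and it covers the usual null cone problems.
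\begin{itemize}
\item[1.] For $\theta=0$, it says that $t$ is outside the null cone of $G$.
\item[2.] For a single tensor in $\C^{d_1}\otimes\dots\otimes\C^{d_k}$ and $\theta_x=1/d_x$, it is semistability under $\SL_{d_1}\times\dots\times\SL_{d_k}$.
\item[3.] For a form of degree $k$ in $d$ variables, viewed as a symmetric tensor, and $\theta=k/d$, it is semistability under $\SL_d$.
\end{itemize}
The components of $f$ that are homogeneous in each slot have the same weight as $f$. So we may always take $f$ homogeneous in each slot.

We will use the first fundamental theorem for the general linear group in two forms \cite[Chapter 5]{GW}. The $\GL(A)$-invariant polynomials on $(U_1\otimes A^*)\oplus(A\otimes U_2)$ are the polynomials in the entries of the matrix product, which lies in $U_1\otimes U_2$. More generally, the $G$-invariant polynomials on $V$ are spanned by \emph{complete contractions}. Such a contraction takes finitely many copies of the tensors $t_e$ and matches every plus leg with a minus leg on the same space.

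\begin{lemma}\label{lem:normal}
Let a format have at most $k$ legs per slot, and let $\theta\in\Q^X$. One can construct a format with spaces indexed by $\bar X\supset X$ and total space $\bar V$, an extension $\bar\theta$ of $\theta$ by entries $0$ and $1$, and polynomial maps $\sigma:V\to\bar V$, $\pi:\bar V\to V$ with $\pi\circ\sigma=\mathrm{id}$, such that the following hold.
\begin{itemize}
\item[1.] Every new slot has two or three legs, on distinct spaces. Two different new slots have at most one space in common.
\item[2.] For $N\ge1$, the map $f\mapsto f\circ\pi$ is a bijection from the homogeneous polynomials of degree $N$ and weight $N\theta$ on $V$ to the polynomials of weight $N\bar\theta$ on $\bar V$.
\item[3.] If such an $f$ is homogeneous in each slot, so is $f\circ\pi$, with degree at most $N$ in each. Count every leg as many times as the degree of its slot. Then each $x\in\bar X$ carries at most $kN$ plus legs and at most $kN$ minus legs.
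\item[4.] Every coordinate of $\sigma(t)$ is $0$, $1$ or a coordinate of $t$. The numbers of new spaces and slots are linear in the original number of legs, and no space has dimension above $\max_e\dim V_e$.
\end{itemize}
\end{lemma}
\begin{proof}
First add a one-dimensional space $E_o$ with $\bar\theta_o=1$, and give every slot one more plus leg, on $o$. This does not change $V$. The group $\GL(E_o)$ acts by scalars, so having weight $N$ at $o$ means being homogeneous of degree $N$. Every slot now has at least two legs.

Next we describe how to \emph{split} a slot $e$. Divide its legs into two lists, so that $V_e=U_1\otimes U_2$. Add a space $A$ with $\dim A=\dim U_1$ and $\bar\theta_A=0$. Replace $e$ by two slots $U_1\otimes A^*$ and $A\otimes U_2$. Matrix multiplication maps the new systems equivariantly onto the old ones. It has a section that fills the two slots with the identity matrix and with $t_e$. By the first fundamental theorem, composition with this multiplication is a weight-preserving bijection onto the polynomials invariant under $\GL(A)$. A polynomial of degree $N_e$ in the slot $e$ acquires degree $N_e$ in both new slots.

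As long as a slot has more than three legs, split it with $U_1$ formed by two of them. Then, for every slot present at that stage, split off each of its legs in turn. Each such slot becomes a \emph{core}, whose legs lie on fresh spaces, together with one two-leg \emph{wire} for each former leg. A fresh space is shared only by a core and one of its wires. Two wires can share only their older space. This gives item 1.

Let $\pi$ and $\sigma$ be the composites of the multiplications and of the sections. Items 2 and 4 follow from the construction. For item 3, all slots descending from an original slot $e$ have the degree $N_e$ of $f$ in $e$, and $\sum_eN_e=N$. A leg on an original space, or on $o$, passes to exactly one descendant of its slot. These spaces therefore carry at most $kN$ legs. A space created by a splitting always carries one plus leg and one minus leg, each counted at most $N$ times.
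\end{proof}

\section{One cubic form for every tensor system}\label{sec:cubic}
The difficulty in passing from a system to one cubic form is that $\SL_n$ may mix all the variables and treats them all alike. We take many copies of each space and of its dual, and tie the copies together by identity matrices. The determinants of these matrices supply most of the weight needed in Proposition \ref{prop:free}. The remaining weight can come only from a polynomial of the original system.

\begin{theorem}\label{thm:universal}
Let a format have at most $k$ legs per slot, and let $\theta\in\Q^X$ have a common denominator $q\ge1$. There are an integer $n$ and an affine map $t\mapsto T(t)$ from $V$ to the nonzero symmetric tensors of size $n$, each entry of $T(t)$ being $0$, $1$ or a coordinate of $t$, with the following properties.
\begin{itemize}
\item[1.] If $J$ is a homogeneous invariant of degree $m\ge1$, then $t\mapsto J(T(t))$ is homogeneous of degree $N=3mq/n$ and has weight $N\theta$. The same holds if $J$ is an $\SL_n$-invariant of cubic forms.
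\item[2.] $T(t)$ is semistable if and only if $t$ is $\theta$-semistable.
\end{itemize}
The map is computable in time polynomial in $\dim V$, the number of legs, $q$ and $\max_x|q\theta_x|$. If $k$, $q$, the $d_x$ and the $|\theta_x|$ are bounded, then $n$ is at most linear in the number of slots.
\end{theorem}
\begin{proof}
Pass to the format of Lemma \ref{lem:normal}. In this proof $x$ and $e$ range over its spaces and slots, and we write $\theta$ for $\bar\theta$. Put
$$\delta=\max_xd_x,\qquad M=4kq\delta,\qquad D=M+q\max_x|\theta_x|,\qquad D_x=D+q\theta_x\ge M .$$

\emph{Construction.} Let $\C^n$ be the direct sum of the following blocks:
\begin{itemize}
\item for each $x$, copies $E_{x,i}$ of $E_x$ for $1\le i\le D_x$, and copies $E'_{x,j}$ of $E_x^*$ for $1\le j\le D$;
\item a line spanned by a vector $y_{x,i,j}$, for each such $x,i,j$;
\item a line spanned by a vector $y_{e,j}$, for each slot $e$ with two legs and each $1\le j\le M$.
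\end{itemize}
We call the vectors $y_{x,i,j}$ and $y_{e,j}$ \emph{tags}. The basis vectors of $\C^n$ are the variables of our cubic forms. Let $\iota_{x,i,j}\in E_{x,i}\otimes E'_{x,j}$ be the identity matrix, viewed as a quadratic form. For $u\in\bar V$ and $j\le M$, let $u_e^{(j)}$ be the cubic form obtained from $u_e$ by placing each plus leg on $x$ in $E_{x,j}$, placing each minus leg on $x$ in $E'_{x,j}$, and multiplying by $y_{e,j}$ if $e$ has two legs. Define
\begin{equation}\label{eq:form}
F(u)=\sum_{x,i,j}\iota_{x,i,j}\,y_{x,i,j}+\sum_e\sum_{j=1}^Mu_e^{(j)}+\frac16\sum_{\text{tags }y}y^3,\qquad T(t)=F(\sigma(t)).
\end{equation}
The bounds on $n$ and on the running time follow from item 4 of Lemma \ref{lem:normal}.

Each summand of \eqref{eq:form} has a type, and we check that two different summands never share a pair of blocks. A repeated block occurs only in a cube $y^3$. Apart from its cube, a tag occurs in exactly one summand. A pair $E_{x,i},E'_{x,j}$ determines the summand $\iota_{x,i,j}y_{x,i,j}$, and occurs in no $u_e^{(j')}$, because the legs of a slot lie on distinct spaces. The summands $u_e^{(j)}$ and $u_{e'}^{(j')}$ have no common block if $j\ne j'$. They have at most one if $j=j'$ and $e\ne e'$, by item 1 of Lemma \ref{lem:normal}. So the set $\cS$ of these types is free. It also follows that every entry of $T(t)$ is $0$, $1$ or a coordinate of $t$.

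\emph{Proof of item 1.} For $g\in\prod_x\GL(E_x)$, let $\hat g\in L$ act by $g_x$ on each $E_{x,i}$, by $g_x^{-\sfT}$ on each $E'_{x,j}$, and trivially on the tags. Then
$$\hat g\cdot F(u)=F(g\cdot u),\qquad\det\hat g=\prod_x\det(g_x)^{D_x-D}=\prod_x\det(g_x)^{q\theta_x}.$$
A nonzero homogeneous $\SL_n$-invariant $J$ of degree $m$ on cubic forms satisfies $J(\hat g\cdot U)=(\det\hat g)^{3m/n}J(U)$, where $3m/n$ is an integer. This includes the restrictions of invariants of tensors. Hence $J\circ F$ has weight $N\theta$ with $N=3mq/n$. By item 2 of Lemma \ref{lem:normal}, $J\circ F=f\circ\pi$ with $f$ of degree $N$ and of the stated weight. Thus $J(T(t))=f(t)$, which proves item 1. With Proposition \ref{prop:basic}, it also proves that $t$ is $\theta$-semistable whenever $T(t)$ is semistable.

\emph{Proof of the converse in item 2.} Suppose $t$ is $\theta$-semistable. By Lemma \ref{lem:normal}, there is a polynomial $f$ on $\bar V$ of weight $N\theta$ with $f(\sigma(t))\ne0$. It has a degree $N_e\le N$ in each slot $e$. Let $b_x$ and $a_x$ be the numbers of plus and minus legs on $x$, counted with these degrees. Both are at most $kN$. The action of the scalars in $\GL(E_x)$ gives $b_x-a_x=d_xN\theta_x$, so
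\begin{equation}\label{eq:legs}
0\le N\theta_x+a_x=\frac{b_x+(d_x-1)a_x}{d_x}\le kN .
\end{equation}

We build a polynomial $h$ as in Proposition \ref{prop:free} from three kinds of factors. A general $U\in\cU_\cS$ has one component for each summand of \eqref{eq:form}: a $d_x\times d_x$ matrix $B_{x,i,j}$, a tensor $u_{e,j}$, or a scalar $\kappa_y$. At $U=T(t)$ these are the identity matrix, $\sigma(t)_e$ and $1$, respectively. The first two kinds of factors are
\begin{equation}\label{eq:simple}
\begin{aligned}
&\det B_{x,i,j},&&\text{of weight }[E_{x,i}]+[E'_{x,j}]+d_x[y_{x,i,j}],\\
&\kappa_y,&&\text{of weight }3[y].
\end{aligned}
\end{equation}
For the third kind, fix $j\le M$. Apply the cofactor matrix $\cof(B_{x,j,j})$ to every minus leg on $x$ of every tensor $u_{e,j}$, and evaluate $f$ on the resulting system. Call this polynomial $f_j(U)$. Then $f_j(T(t))=f(\sigma(t))\ne0$.

To find the weight of $f_j$, let an element of $L$ act by $g$ on $E_{x,j}$, by $g'$ on $E'_{x,j}$, and by $\zeta$ on $y_{x,j,j}$. It sends $B=B_{x,j,j}$ to $\zeta gBg'^{\sfT}$, and a vector $v\in E'_{x,j}$ to $g'v$. Since $\cof(B)=\det(B)B^{-\sfT}$ for invertible $B$, it sends $\cof(B)v$ to
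$$\zeta^{d_x-1}\det(g)\det(g')\;g^{-\sfT}\cof(B)v .$$
So, up to a scalar factor, the modified leg transforms as a vector of $E_{x,j}^*$. Therefore $f_j$ has weight
\begin{equation}\label{eq:fj}
\sum_x\Bigl((N\theta_x+a_x)[E_{x,j}]+a_x[E'_{x,j}]+(d_x-1)a_x[y_{x,j,j}]\Bigr)+\sum_eN_e[y_{e,j}],
\end{equation}
where the last sum runs over the slots with two legs.

We now assign nonnegative rational exponents to these factors so that every block receives total weight $1$. Give each $f_j$ the exponent $q/(MN)$. For $j\le M$, the blocks $E_{x,j}$ and $E'_{x,j}$ then receive
$$\alpha_x=\frac{q(N\theta_x+a_x)}{MN},\qquad\beta_x=\frac{qa_x}{MN},$$
respectively. By \eqref{eq:legs}, both lie between $0$ and $qk/M=1/(4\delta)$. The weight still missing on $E_{x,i}$ is $p_i=1-\alpha_x$ for $i\le M$, and $p_i=1$ otherwise. On $E'_{x,j}$ it is $p'_j=1-\beta_x$ for $j\le M$, and $p'_j=1$ otherwise. Since $M\alpha_x=q\theta_x+M\beta_x$, the two totals agree:
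$$S_x:=\sum_{i=1}^{D_x}p_i=D-M\beta_x=\sum_{j=1}^Dp'_j,\qquad S_x\ge M-qk\ge3\delta .$$
Give $\det B_{x,i,j}$ the exponent $p_ip'_j/S_x\le1/(3\delta)$. By \eqref{eq:simple}, every block $E_{x,i}$ and $E'_{x,j}$ now has weight exactly $1$.

The weight on a tag $y_{x,i,j}$ is at most $d_x/(3\delta)+(d_x-1)/(4\delta)<1$. The weight on a tag $y_{e,j}$ is $qN_e/(MN)\le q/M<1$. So a positive rational exponent on each $\kappa_y$ brings every tag to weight $1$.

Multiply all the exponents by a common denominator $K$, and let $h$ be the corresponding product. It is a polynomial of weight $K\sum_W[W]$, and none of its factors vanishes at $T(t)$. By Proposition \ref{prop:free}, $T(t)$ is semistable.
\end{proof}

In the three cases listed in Section \ref{sec:systems}, with tensors given by the full list of their entries, $q$ and the $|q\theta_x|$ are bounded by a polynomial in the input size. All these null cone problems therefore reduce in polynomial time to the one for cubic forms, and to the one for three-tensors.

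\section{Application to straight-line programs}\label{sec:programs}
Fix the wiring of a program with $s$ gates. We attach to it the format with spaces $E_1,\dots,E_s$, all equal to $\C^2$, and with $s+1$ slots:
$$t_1\in E_1,\qquad t_i\in E_{i'}^*\otimes E_{i''}^*\otimes E_i\quad(2\le i\le s),\qquad t_0\in E_s^* .$$
We regard $t_i$, for $i\ge2$, as a bilinear map $E_{i'}\times E_{i''}\to E_i$. For any system $t$ in this format, define vectors $u_i\in E_i$ and a scalar $Z(t)$ by
$$u_1=t_1,\qquad u_i=t_i(u_{i'},u_{i''}),\qquad Z(t)=t_0(u_s).$$
The polynomial $Z$ is $G$-invariant. It is homogeneous of degree $w=1+w_s$, where
\begin{equation}\label{eq:w}
w_1=1,\qquad w_i=1+w_{i'}+w_{i''}.
\end{equation}
By induction $w_i\le2^i-1$, so $w\le2^s$.

\begin{lemma}\label{lem:ring}
Every $G$-invariant polynomial on this format is a polynomial in $Z$.
\end{lemma}
\begin{proof}
Consider a complete contraction. For $i\ge1$, a copy of $t_i$ has exactly one plus leg. That leg is matched with a leg of a copy of $t_0$, or of a copy of some $t_l$ with $l>i$; call this copy its parent. Following parents always ends at a copy of $t_0$. So the contraction is a disjoint union of trees, each rooted at a copy of $t_0$.

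The only slot with a plus leg on $E_i$ is $t_i$. Hence, by induction on $i$, the subtree attached to any minus leg on $E_i$ evaluates to $u_i$. Every tree therefore evaluates to $Z(t)$, and the contraction is a power of $Z$. The first fundamental theorem concludes the proof.
\end{proof}

\begin{theorem}\label{thm:value}
Let $t\mapsto T(t)$ be the map of Theorem \ref{thm:universal} for the format above and $\theta=0$, $q=1$. Its size satisfies $2s\le n=O(s)$. If $Z(t')\ne0$, then $T(t')$ is semistable, and for every system $t$
\begin{equation}\label{eq:value}
\val(T(t))=\val(T(t'))+\frac6{nw}\log\left|\frac{Z(t)}{Z(t')}\right| .
\end{equation}
For a program with this wiring and output $z$, one can construct in polynomial time systems $t,t^0$ with entries $0,\pm1$ such that $Z(t)=z$ and $Z(t^0)=1$. The tensors $T=T(t)$ and $T^0=T(t^0)$ have entries $0,\pm1$ and satisfy
$$\val(T)=\val(T^0)+\frac6{nw}\log|z| .$$
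\end{theorem}
\begin{proof}
Here $k\le3$ and all $d_x=2$, so $n=O(s)$. Also $n\ge2s$, since $\C^n$ contains a copy of each $E_i$. As $Z$ has weight zero and positive degree, $T(t')$ is semistable by Theorem \ref{thm:universal}.

Let $J$ be a homogeneous invariant of degree $m\ge1$. By item 1 of Theorem \ref{thm:universal} and Lemma \ref{lem:ring}, there is a constant $c_J$ such that, for all $t$,
\begin{equation}\label{eq:pullback}
J(T(t))=c_J\,Z(t)^{3m/(nw)},
\end{equation}
where $c_J=0$ unless the exponent is an integer. If $Z(t)=0$, then $\val(T(t))=-\infty$ by Proposition \ref{prop:basic}, and \eqref{eq:value} holds. Otherwise choose $\mu\in\C$ with $Z(t)=\mu^{nw}Z(t')$. Then
$$J(T(t))=\mu^{3m}J(T(t'))=J(\mu^3T(t'))$$
for every such $J$. Item 2 of Proposition \ref{prop:basic} gives $\val(T(t))=\val(T(t'))+6\log|\mu|$, which is \eqref{eq:value}.

For the last statement, write vectors of $\C^2$ as $a=(a_0,a_1)$ and $b=(b_0,b_1)$. Put $t_1=(1,1)$, $t_0(a)=a_1$, and
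$$t_i(a,b)=\begin{cases}(a_0b_0,\ a_1b_1)&\text{if }\circ_i\text{ is }\times,\\(a_0b_0,\ a_1b_0\pm a_0b_1)&\text{if }\circ_i\text{ is }\pm.\end{cases}$$
By induction $u_i=(1,z_i)$, so $Z(t)=z$. The system $t^0$ is the same, except that its covector is $a\mapsto a_0$.
\end{proof}

\begin{remark}
For the program $z_i=z_{i-1}\times z_{i-1}$ we have $z=1$ and $w=2^s$. The resulting cubic form is semistable. By \eqref{eq:pullback}, which also holds for $\SL_n$-invariants of cubic forms, every homogeneous invariant of positive degree below $n2^s/3$ vanishes on it. So, for infinitely many $n$, invariants of degree $2^{\Omega(n)}$ are needed to define the null cone of one cubic form, or of one three-tensor. Derksen and Makam \cite{DM} proved exponential degree bounds for tuples of cubic forms and of tensors.
\end{remark}

\section{Application to identity testing and sign testing}\label{sec:hard}
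Formula \eqref{eq:value} sees only the absolute value of the output. The following lemma converts a sign into a comparison of two absolute values that differ by a constant factor.

\begin{lemma}\label{lem:sign}
From a program with $s$ gates and output $z$, one can construct in polynomial time two programs with the same wiring, $O(s)$ gates and nonzero outputs $z_+,z_-$, such that $|z_+/z_-|\ge2$ if $z>0$, and $|z_+/z_-|\le1/2$ if $z\le0$.
\end{lemma}
\begin{proof}
Let $K_j=2^{2^j}$, so that $K_j=K_{j-1}^2$. Put $\xi_{s+1}=2z-1$, which is positive exactly when $z>0$ and satisfies $1\le|\xi_{s+1}|\le K_{s+1}$. For $j=s+1,\dots,1$ define
$$\xi_{j-1}=\frac1{2K_{j-1}}\Bigl(\xi_j+\frac{K_j}{\xi_j}\Bigr).$$
The function $\xi+K_j/\xi$ is odd and maps $[1,K_j]$ into $[2K_{j-1},K_j+1]$. By induction, all the $\xi_j$ have the same sign and $1\le|\xi_j|\le K_j$. In particular $1\le|\xi_0|\le2$.

Write $\xi_j=a_j/b_j$, with $a_{s+1}=2z-1$, $b_{s+1}=1$ and
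$$a_{j-1}=a_j^2+K_jb_j^2,\qquad b_{j-1}=2K_{j-1}a_jb_j .$$
These nonzero integers are computed with $O(s)$ gates. Let $z_\pm=a_0\pm3b_0$, so that the two programs differ only in their last operation. The ratio $|z_+/z_-|=|\xi_0+3|/|\xi_0-3|$ is at least $2$ for $\xi_0\in[1,2]$, and lies in $(0,1/2]$ for $\xi_0\in[-2,-1]$.
\end{proof}

\begin{theorem}\label{thm:hard}
Consider symmetric tensors $T$ of size $n$ with entries $0,\pm1$.
\begin{itemize}
\item[1.] $\ACIT$ has a polynomial-time many-one reduction to deciding whether $\val(T)=-\infty$. Equivalently, it reduces to distinguishing $\inf\|\rgrad\,\varphi_T\|\ge\gamma_n$ from $\inf\|\rgrad\,\varphi_T\|=0$.
\item[2.] $\ACIT$ can be decided in polynomial time with two calls to an oracle that returns $\val(T)$, for semistable $T$, with error at most $1/(12n)$.
\item[3.] $\PosSLP$ can be decided in polynomial time with two calls to an oracle that returns $\val(T)$, for semistable $T$, with error at most $2^{-n}$.
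\end{itemize}
The statements about $\val(T)$ hold equally for the infimum of $\varphi_T(P,P,P)$ over real positive-definite matrices $P$.
\end{theorem}
\begin{proof}
By the first result quoted in Section \ref{sec:slp}, we may replace $\ACIT$ by $\EquSLP$. Let a program have $s$ gates and output $z$. The tensor of Theorem \ref{thm:value} has $\val(T)=-\infty$ exactly when $z=0$. With item 3 of Proposition \ref{prop:basic}, this proves item 1.

For item 2, extend the program so that it computes $2=1+1$, then $K_s=2^{2^s}$ by $s$ squarings, and finally $K_sz+1$. This output is never zero, so both tensors $T,T^0$ of Theorem \ref{thm:value} are semistable. By \eqref{eq:w}, the gate computing $K_s$ has degree $2^{s+2}-1$, and the extended program has $w\le5\cdot2^s+2\le6\cdot2^s$. If $z=0$, then $\val(T)=\val(T^0)$. If $z\ne0$, then $|K_sz+1|\ge K_s-1\ge2^{2^{s-1}}$, and
$$\val(T)-\val(T^0)\ge\frac6{6n2^s}\,2^{s-1}\log2>\frac1{3n}.$$
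The two oracle calls give this difference with error at most $1/(6n)$, which separates the two cases.

For item 3, let $t_+,t_-$ be the systems of the two programs of Lemma \ref{lem:sign}. They have the same format, and $T(t_+)$, $T(t_-)$ are semistable. By \eqref{eq:value}, the difference $\val(T(t_+))-\val(T(t_-))$ is positive if $z>0$ and negative otherwise. Its absolute value is at least $6\log2/(nw)$. If the two programs have $s'$ gates, then $n\ge2s'\ge4$, so $w\le2^{s'}\le2^{n/2}$ and $n\le2^{n/2}$. The absolute value therefore exceeds $4\cdot2^{-n}$, and two oracle calls determine the sign.

The last statement is item 4 of Proposition \ref{prop:basic}.
\end{proof}

\begin{remark}
By the diameter and capacity bounds of \cite{BFGOWW}, a semistable tensor with entries $0,\pm1$ has a point within $\epsilon$ of the optimal value at distance $R\le2^{\poly(n)}\log(2/\epsilon)$ from the identity. The methods of \cite{BFGOWW,HNW} have costs polynomial in $R$ and $\log(1/\epsilon)$, whereas the Euclidean ellipsoid method depends on $R$ only through $\log R$. Item 3 shows that such a logarithmic dependence is impossible for the explicit function \eqref{eq:cost}, in the Turing model, unless $\PosSLP\in\mathsf P$.
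\end{remark}

\section{Conclusion}
We have shown that one smooth geodesically convex cost on positive-definite matrices encodes both arbitrary tensor systems and arbitrary arithmetic circuits. Closed forms for the geodesics, gradient and Hessian make each step of an algorithm cheap. Even together with geodesic convexity, they do not yield the optimal value in polynomial time unless exact real arithmetic can be simulated efficiently. In the other direction, a deterministic polynomial-time algorithm for the null cone of cubic forms would solve all the null cone problems of Section \ref{sec:systems}, and polynomial identity testing with them.

We do not know matching upper bounds. It remains open whether the null cone problem has a randomized polynomial-time algorithm, and whether $\val(T)$ can be approximated to high accuracy in polynomial time with an oracle for $\PosSLP$. By Theorem \ref{thm:universal}, the first question needs to be answered only for cubic forms.

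\end{document}
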